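\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{stats*}{Statements}
\theoremstyle{definition}
\newtheorem*{defA*}{Condition A}
\newtheorem*{defB*}{Condition B}
\newtheorem*{nots*}{Notations}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cp}{\mathbb{C}_+}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ord}{\mathrm{O}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}
\title{{\Large\textbf{A universal bound and eventual periodicity\\
for the defocusing mKdV equation on the half-line}}}
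\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long-time behavior of solutions of the Dirichlet problem for the defocusing modified Korteweg--de Vries (mKdV) equation in the quarter plane, with no restriction on the size of the data. After a time that depends only on the initial function, every solution obeys the sharp bound $|q(x,t)|\le 1/x$, whatever its boundary values. It follows that two solutions with the same Dirichlet value approach each other at a universal rate. If the Dirichlet value is asymptotically periodic and has bounded derivatives, the solution converges uniformly, with all derivatives, to a unique periodic solution. In particular the two unknown Neumann values are asymptotically periodic. The same holds for almost periodic data. Finally, we describe all the periodic limits by discrete scattering data and give the characteristic properties A--B of these data.
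\end{abstract}

\section{Introduction}
\subsection{}
The method of A.S.~Fokas \cite{F97} represents solutions of integrable equations on the half-line through the spectral data of both equations of the Lax pair. For the mKdV equation it was developed in \cite{BFS}, and A.~Boutet de Monvel and V.~Kotlyarov \cite{BK} studied the characteristic properties of the scattering data by means of Marchenko equations. The representation involves the three boundary values $q(0,t)$, $q_x(0,t)$, $q_{xx}(0,t)$, of which only one can be prescribed. To obtain long-time asymptotics from it, one has to know in advance how the other two behave as $t\to\infty$. In \cite{BK} they are assumed to decrease rapidly.

P.~Deift \cite[Problem 14]{D} singled out this difficulty as the basic obstacle of the theory. As a test case he asked for the long-time behavior of the nonlinear Schr\"odinger (NLS) equation with Dirichlet value $\sin\omega t$. For the Korteweg--de Vries (KdV) equation the question comes from wave tank experiments, in which a periodic wavemaker produces an eventually periodic motion; see \cite{BL}.

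Several partial answers are known. For NLS with decaying Dirichlet data, the decay of the Neumann value was studied by D.C.~Antonopoulou and S.~Kamvissis \cite{AK}. For NLS with periodic data, the asymptotic results of \cite{BIK} and the admissibility conditions of \cite{LF} presuppose the asymptotic form of the Neumann value. Eventual periodicity is known for the linearized KdV equation \cite{BL}, and for small forcing of the KdV equation with damping \cite{BSZ}. Without damping, periodicity of the Neumann values has been verified in the first orders of an expansion in the amplitude, by J.~Lenells and A.S.~Fokas for NLS \cite{LF2} and by J.L.~Bona and J.~Lenells for KdV \cite{BL}. The work closest to ours is that of G.~Hwang and A.S.~Fokas \cite{HF}, who did this to third order for the mKdV equation with a sine wave as Dirichlet value. A recent account of the difficulties of the periodic problem is given in \cite{AK2}.

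\subsection{}
In this paper we answer the question for the defocusing mKdV equation
\begin{equation}\label{mkdv}
q_t+q_{xxx}-6q^2q_x=0,\qquad x\in\R_+=[0,\infty),
\end{equation}
for data of arbitrary amplitude and shape. As in \cite{BK}, a \emph{solution in the quarter plane} is a real-valued solution $q\in C^\infty(\R_+;\Sch(\R_+))$, where $\Sch(\R_+)$ is the Schwartz space in $x$. We write
\[
u(x)=q(x,0),\quad v(t)=q(0,t),\quad v_1(t)=q_x(0,t),\quad v_2(t)=q_{xx}(0,t).
\]
Every pair of smooth data $u\in\Sch(\R_+)$, $v$ that is compatible at the corner determines such a solution (Lemma \ref{exist}). Nothing will be assumed about $v_1$ and $v_2$.

Let $C_b^\infty$ denote the smooth functions which are bounded together with all their derivatives. The long-time limits will belong to the class
\[
\cE=\{q\in C_b^\infty(\R_+\times\R)\mid q\text{ is real, solves \eqref{mkdv}, and } x|q(x,t)|\le1\}.
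\]

Our proof rests on two observations. First, the Marchenko kernel solves the linear Airy equation on the half-line, and its boundary values come from a reflection coefficient of modulus less than one. The Poisson kernel of the Airy equation is positive, so this bound propagates into the interior. It yields $|q|\le1/x$. Second, under this bound the equation contracts a weighted $L^2$ distance.

Bounds independent of the boundary data are familiar for elliptic equations with absorption, from the work of Keller and Osserman. The treatment of the Marchenko operator through the symbols of a Hankel operator is in the spirit of \cite{GR}. The weighted energy identities are of Kato's type \cite{K}.

\subsection{Periodic scattering data}\label{data}
Fix a period $\tau>0$. For each integer $n\ne0$ let $k_n$ be the root of $8k^3=2\pi n/\tau$ with $\Im k>0$. It lies on one of the rays $\arg k=\pi/3$, $2\pi/3$. We consider sets
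\[
\cR=\{c_n\in\mathbb C,\ n\neq0;\quad \varepsilon\in\{0,1,-1\};\quad x_0\in\R\},
\]
where $x_0$ is omitted if $\varepsilon=0$, and we put
\begin{equation}\label{Hper}
H(y,t)=\sum_{n\ne0}c_n\ee^{\ii k_ny+8\ii k_n^3t},\qquad y\ge0 .
\end{equation}

\begin{defA*}
\textit{Conditions on} $c_n$:
\begin{itemize}
\item $c_{-n}=\bar c_n$, and $c_n$ decreases faster than any power of $|n|$.
\item For every $t$, the operator with kernel $H(y+y',t)$ has norm less than $1$ in $L^2(\R_+)$.
\end{itemize}
\end{defA*}

Under Condition A the Marchenko equations
\begin{align}
&\alpha(x,y,t)+\int_0^\infty\beta(x,s,t)H(2x+y+s,t)\,\dd s=0,\label{M1}\\
&\beta(x,y,t)+H(2x+y,t)+\int_0^\infty\alpha(x,s,t)H(2x+y+s,t)\,\dd s=0\label{M2}
\end{align}
have a unique solution in $L^2(\R_+,\dd y)$ for every $x\geq0$. The function $q^0(x,t)=-2\beta(x,0,t)$ is $\tau$-periodic in $t$ and decreases exponentially in $x$. If $\varepsilon=\pm1$, let
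\begin{equation}\label{sigma}
\sigma(x,t)=x+x_0-\int_x^\infty\Bigl[\exp\Bigl(2\varepsilon\int_s^\infty q^0(s',t)\,\dd s'\Bigr)-1\Bigr]\dd s .
\end{equation}

\begin{defB*}
\textit{Condition on} $x_0$: if $\varepsilon=\pm1$, then $\sigma(0,t)>0$ for all $t$.
\end{defB*}

Since $\sigma$ increases with $x$, we can then define
\begin{equation}\label{qR}
q_\cR=q^0\quad\text{if }\varepsilon=0,\qquad\qquad
q_\cR=q^0+\varepsilon\,\frac{\sigma_x}{\sigma}\quad\text{if }\varepsilon=\pm1 .
\end{equation}

\subsection{Main theorem}

\begin{thm*}
\textup{I.} For every $u\in\Sch(\R_+)$ there is a time $T_0(u)$, with $T_0(0)=0$, such that every solution in the quarter plane with initial function $u$ satisfies
\begin{equation}\label{univ}
|q(x,t)|\le\frac1x\qquad\text{for }x>0,\ t\ge T_0(u).
\end{equation}

\textup{II.} Let $q,\tilde q$ be solutions in the quarter plane with initial functions $u,\tilde u$ and the same Dirichlet value. Then, with an absolute constant $C$,
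\[
\int_0^\infty x^{2/3}|q-\tilde q|^2(x,t)\,\dd x\le C(t-T)^{-1/9}\quad\text{for }t>T=\max\{T_0(u),T_0(\tilde u)\}.
\]

\textup{III.} For every real $v^*\in C_b^\infty(\R)$ there is exactly one $q^*\in\cE$ with $q^*(0,t)=v^*(t)$. If $v^*$ is $\tau$-periodic or almost periodic, then so is $q^*$ as a function of $t$, together with its derivatives. If $q$ is a solution in the quarter plane with $v\in C_b^\infty(\R_+)$ and $v(t)-v^*(t)\to0$, then for all $n\geq0$
\begin{equation}\label{conv}
\sup_{x\ge0}\bigl|\partial_x^n(q-q^*)(x,t)\bigr|\to0\qquad\text{as }t\to\infty.
\end{equation}
If $v=v^*$ for large $t$, the left-hand side is $\ord(t^{-\delta})$ for every $\delta<1/18$.

\textup{IV.} The map $\cR\mapsto q_\cR(0,\cdot)$ is a bijection from the sets $\cR$ satisfying Conditions \textup{A--B} onto the real smooth $\tau$-periodic functions. If $v^*=q_\cR(0,\cdot)$, then $q^*=q_\cR$.
\end{thm*}

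\begin{rem*}
By \eqref{conv}, an asymptotically periodic Dirichlet value produces asymptotically periodic Neumann values $v_1,v_2$. Their limits have the same period and do not depend on $u$. By Part IV, the periodic triples that occur as limits of $(v,v_1,v_2)$, with $v\in C_b^\infty$, are exactly the boundary values of the functions $q_\cR$.
\end{rem*}

\begin{rem*}
Let $v^*(t)=A\sin\omega t$ with any $A$ and any $\omega>0$. Uniqueness gives $q^*(x,t+\pi/\omega)=-q^*(x,t)$, which forces $\varepsilon=0$. So for every initial function the solution tends to one and the same exponentially localized periodic wave, given by \eqref{Hper}--\eqref{M2}. This settles the analogue of Deift's test case for equation \eqref{mkdv}.
\end{rem*}

\begin{rem*}
If $v^*\equiv A>0$, then $q^*=(x+A^{-1})^{-1}$. Hence the constant $1$ in \eqref{univ} cannot be lowered. We do not claim that the exponent $1/18$ is optimal. The sign of the nonlinearity is essential. For the focusing equation solitons violate \eqref{univ}, and no decaying stationary solution has a nonzero Dirichlet value.
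\end{rem*}

\section{The Jost solution and the Marchenko kernel}

\begin{nots*}
$\cH^2$ and $\cH^\infty$ are the Hardy spaces of the upper half-plane $\Cp$. We put $\check\rho(y)=\frac1{2\pi}\int_\R\rho(k)\ee^{\ii ky}\dd k$. Thus $\rho\in L^2(\R)$ belongs to $\cH^2$ if and only if $\check\rho=0$ for $y>0$. We call $\rho\in L^2(\R)$ a \emph{symbol} of a function $F$ on $\R_+$ if $\check\rho=F$ for almost all $y>0$.
\end{nots*}

Let $q$ be a solution in the quarter plane. Equation \eqref{mkdv} is the compatibility condition of the system
\begin{equation}\label{lax}
\psi_x=\begin{pmatrix}-\ii k&q\\ q&\ii k\end{pmatrix}\psi,\qquad
\psi_t=\begin{pmatrix}V_{11}&V_{12}\\ V_{21}&-V_{11}\end{pmatrix}\psi,
\end{equation}
where $V_{11}=-4\ii k^3-2\ii kq^2$, and $V_{12},V_{21}$ equal $4k^2q\pm2\ii kq_x+2q^3-q_{xx}$ respectively. We recall the standard properties of its Jost solution; see \cite{FT} and \cite[\S2.1]{BK}.

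\subsubsection*{Properties of the Jost solution}
\begin{enumerate}
\item For $\Im k\ge0$ the system \eqref{lax} has the solution $\psi=\ee^{\ii kx+4\ii k^3t}(b,a)^T$ with
\[
a=1+\int_0^\infty\alpha(x,y,t)\ee^{\ii ky}\dd y,\qquad b=\int_0^\infty\beta(x,y,t)\ee^{\ii ky}\dd y .
\]
The kernels $\alpha,\beta$ are real and smooth. Locally uniformly in $t$, all their derivatives decrease rapidly as $x+y\to\infty$.
\item The kernels satisfy
\begin{equation}\label{goursat}
\alpha_x=q\beta,\qquad\beta_x=2\beta_y+q\alpha,\qquad q(x,t)=-2\beta(x,0,t).
\end{equation}
They are obtained by successive approximations from
\begin{equation}\label{volt}
\begin{aligned}
\alpha(x,y)&=-\int_x^\infty q(s)\beta(s,y)\,\dd s,\\
\beta(x,y)&=-\tfrac12q\bigl(x+\tfrac y2\bigr)-\int_0^{y/2}q(x+s)\alpha(x+s,y-2s)\,\dd s .
\end{aligned}
\end{equation}
\item $|a|^2-|b|^2=1$ for $k\in\R$, and $a\ne0$ for $\Im k\ge0$. Both facts follow from $(|\psi_2|^2-|\psi_1|^2)_x=-2\Im k\,|\psi|^2$.
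\end{enumerate}

We define the reflection coefficient and the \emph{Marchenko kernel} of $q$ by
\[
r(k,t)=-\frac{\bar b}{a}\Big|_{x=0}\quad(k\in\R),\qquad H(y,t)=\check r(y,t)\quad(y>0).
\]
Property 3 gives $\sup_k|r(k,t)|<1$. The next lemma is essentially contained in \cite[\S4]{BK}. We include a proof which does not involve the behavior of the boundary values at $t=\infty$.

\begin{lem}\label{kernel}
The kernel $H$ belongs to $C^\infty(\R_+;\Sch(\R_+))$ and satisfies
\begin{equation}\label{airy}
H_t+8H_{yyy}=0 .
\end{equation}
Equations \eqref{M1}, \eqref{M2} hold for all $x,y\ge0$. Equation \eqref{M2} at $x=0$ determines $H$ uniquely from $\alpha,\beta$.
\end{lem}

\begin{proof}
Let $a_0,b_0$ be the values of $a,b$ at $x=0$. By Wiener's lemma, $1/a_0=1+\int_0^\infty\gamma(y,t)\ee^{\ii ky}\dd y$, where $t\mapsto\gamma(\cdot,t)\in L^1(\R_+)$ is smooth. Therefore
\[
H(y,t)=-\beta(0,y,t)-\int_0^\infty\gamma(s,t)\beta(0,y+s,t)\,\dd s .
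\]
This gives the regularity of $H$. The same formula results from inverting the convolution in \eqref{M2} at $x=0$, which proves the last assertion.

For real $k$ the $t$-equation at $x=0$ gives
\[
\partial_ta_0=V_{21}b_0-(V_{11}+4\ii k^3)a_0,\qquad
\partial_t\bar b_0=(4\ii k^3-V_{11})\bar b_0+V_{21}\bar a_0 .
\]
Hence $r_t=8\ii k^3r-V_{21}/a_0^2$. The last term is a polynomial times a function in $\cH^\infty$, so its transform vanishes for $y>0$. This proves \eqref{airy}.

Let $\phi$ solve the $x$-equation with $\phi=(1,0)^T$ at $x=0$. For real $k$,
\[
\frac{\ee^{\ii kx}\phi}{a_0}=\begin{pmatrix}\bar a\\ \bar b\end{pmatrix}+r\,\ee^{2\ii kx}\begin{pmatrix}b\\ a\end{pmatrix},
\]
because both sides, multiplied by $\ee^{-\ii kx}$, solve the $x$-equation and they agree at $x=0$. The entries of the left-hand side belong to $\cH^\infty$. Taking transforms for $y>0$ we obtain \eqref{M1} and \eqref{M2}.
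\end{proof}

\section{Analysis of the linear problem}

We now solve \eqref{airy} on the half-line. Let $\nu=\ee^{2\pi\ii/3}$ and
\begin{gather*}
E(x,t)=(3t)^{-1/3}\Ai\bigl(x(3t)^{-1/3}\bigr),\qquad p(x,t)=3E_{xx}=\frac xtE,\\
G(x,\xi,t)=\sum_{j=0}^2\nu^jE(x-\nu^j\xi,t),\qquad x,\xi\ge0 .
\end{gather*}
Here $E$ is the fundamental solution of $h_t+h_{xxx}=0$. It is known that $p(x,\cdot)$ is the density of the one-sided stable law of index $1/3$; see e.g.\ \cite{OD}.

\subsubsection*{Properties of the Green function}
\begin{enumerate}
\item $G_t=-G_{xxx}=G_{\xi\xi\xi}$. At $\xi=0$ we have $G=G_\xi=0$ and $G_{\xi\xi}=p$.
\item At $x=0$ we have $G=0$, hence also $G_{xxx}=0$. This is the identity $\sum_j\nu^j\Ai(\nu^j\zeta)=0$.
\item $G(x,\xi,t)=t^{-1/3}G(xt^{-1/3},\xi t^{-1/3},1)$, and for all $n\ge0$
\begin{equation}\label{Gest}
|\partial_x^nG(x,\xi,1)|\le C_n(1+x)^{-n}(1+\xi)^{2n}.
\end{equation}
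\end{enumerate}
To check \eqref{Gest}, recall that $|\Ai^{(n)}(\zeta)|\le C_n(1+|\zeta|)^{n/2}|\exp(-\frac23\zeta^{3/2})|$ for $|\arg\zeta|\le\pi/3$ and for $\zeta<0$. The points $x-\nu^j\xi$ lie in this set, which gives \eqref{Gest} for $x\le2\xi$. For $x>2\xi$ they satisfy $|\arg\zeta|\le\pi/6$ and $|\zeta|\ge x/2$, so the decay in $x$ is exponential.

\begin{lem}\label{green}
For $x>0$, $y\ge0$ and $t>0$,
\begin{equation}\label{rep}
H(2x+y,t)=\int_0^tp(x,s)H(y,t-s)\,\dd s+\int_0^\infty G(x,\xi,t)H(2\xi+y,0)\,\dd\xi .
\end{equation}
\end{lem}

\begin{proof}
The function $h(x,t)=H(2x+y,t)$ solves $h_t+h_{xxx}=0$. Property 1 and three integrations by parts give
\[
\frac{\dd}{\dd s}\int_0^\infty G(x,\xi,t-s)h(\xi,s)\,\dd\xi=p(x,t-s)h(0,s),\qquad 0\le s<t.
\]
Let $s\to t$. The term $j=0$ of the integral tends to $h(x,t)$, as one sees by extending $h$ to a Schwartz function on the line. The terms $j=1,2$ tend to zero, because $\Re(x+\ee^{\pm\ii\pi/3}\xi)^{3/2}\ge x^{3/2}$ for $\xi\ge0$.
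\end{proof}

We shall apply to \eqref{rep} the operator
\[
\Lambda=1-x\partial_x+\tfrac12x^2\partial_x^2 .
\]
Its first useful feature is that $\Lambda p$ is again a probability density in time. Indeed, $\Lambda(xE)=\frac12x^3E_{xx}$. With $\zeta=x(3s)^{-1/3}$ we therefore have
\[
\Lambda p(x,s)=\frac{x^4}{6s^2}E(x,s)>0,\qquad \Lambda p(x,s)\,|\dd s|=\tfrac32\zeta^3\Ai(\zeta)\,|\dd\zeta| .
\]
Moreover $\int_0^\infty\zeta^3\Ai=\int_0^\infty\zeta^2\Ai''=2\int_0^\infty\Ai=\frac23$. Hence, with an absolute constant $c>0$,
\begin{equation}\label{deficit}
\int_0^t\Lambda p(x,s)\,\dd s=1-\frac32\int_0^{x(3t)^{-1/3}}\zeta^3\Ai(\zeta)\,\dd\zeta\le1-c\min\{1,x^4t^{-4/3}\}.
\end{equation}

\begin{lem}\label{symbols}
There is a time $T_0(u)$, with $T_0(0)=0$, such that for $x>0$ and $t\ge T_0(u)$:

\textup{(a)} the function $y\mapsto\Lambda H(2x+y,t)$ has a symbol $\rho$ with $|\rho|\le1$;

\textup{(b)} the function $y\mapsto x^n\partial_x^nH(2x+y,t)$ has a symbol bounded by a constant that depends only on $n$ and $u$.
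\end{lem}

\begin{proof}
By \eqref{rep}, a symbol of $\Lambda H(2x+y,t)$ is
\[
\rho(k)=\int_0^t\Lambda p(x,s)\,r(k,t-s)\,\dd s+\int_0^\infty I(y)\ee^{-\ii ky}\dd y,
\]
where $I(y)=\int_0^\infty\Lambda G(x,\xi,t)H(2\xi+y,0)\,\dd\xi$. If $u=0$, then $I=0$, and $|\rho|\le1$ by \eqref{deficit}.

Let $u\ne0$ and $t\ge1$. Taylor's formula reads $\Lambda h(x)=h(0)+\frac12\int_0^xs^2h'''(s)\,\dd s$. By Property 2, $|\Lambda G(x,\xi,1)|\le x^4\sup_{s\le x}|\partial_x^4G(s,\xi,1)|$. We use this for $x\le1$, together with \eqref{Gest} and scaling, and get
\[
|\Lambda G(x,\xi,t)|\le Ct^{-1/3}\min\{1,x^4t^{-4/3}\}(1+\xi)^8 .
\]
The function $H(\cdot,0)$ is of Schwartz class and depends only on $u$. Hence
\[
\|I\|_{L^1}\le C(u)\,t^{-1/3}\min\{1,x^4t^{-4/3}\}.
\]
Choose $T_0\ge1$ with $C(u)T_0^{-1/3}\le c$. Then \eqref{deficit} gives (a).

For (b) replace $\Lambda$ by $x^n\partial_x^n$. The integral $\int_0^\infty|x^n\partial_x^np(x,s)|\,\dd s$ is finite, and by scaling it does not depend on $x$. By \eqref{Gest}, $|x^n\partial_x^nG|\le C_n(1+\xi)^{2n}$ for $t\ge1$.
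\end{proof}

\section{The universal bound}

Fix $x>0$ and put
\[
z=-2\ii kx,\qquad d(k)=1+z+\tfrac12z^2 .
\]
Then $\Re z>0$ in $\Cp$, and $|d|^2=1+4k^4x^4$ on $\R$. On functions of $2x+y$, the operator $\Lambda$ acts as $L=1-2x\partial_y+2x^2\partial_y^2$, which is the Fourier multiplier $d$. We shall use the following rule for $F\in\Sch(\R_+)$:
\begin{equation}\label{divide}
\text{if $\rho$ is a symbol of $LF$, then $\rho/d$ is a symbol of $F$.}
\end{equation}
Indeed, the difference of $F$ and the transform of $\rho/d$ belongs to $L^2(\R_+)$ and is annihilated by $L$. But the kernel of $L$ is spanned by the growing exponentials $\ee^{(1\pm\ii)y/2x}$.

Part I of the theorem follows from Lemma \ref{symbols}(a) and the next lemma.

\begin{lem}\label{key}
Fix $x>0$ and $t$. If $y\mapsto\Lambda H(2x+y,t)$ has a symbol $\rho$ with $|\rho|\le1$, then $x|q(x,t)|\le1$.
\end{lem}

\begin{proof}
Below $a,b,\beta,q$ are taken at the given point $(x,t)$. By \eqref{divide}, $\rho/d$ is a symbol of $H(2x+\cdot,t)$. The function $a\rho/d$ is integrable, so its transform $g$ is bounded and continuous on $\R$. Equation \eqref{M2} says that $g(y)=-\beta(y)$ for $y>0$. Consequently
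\[
B=\bar b+\frac{a\rho}{d}
\]
belongs to $\cH^2$, and $B(k)=\int_0^\infty g(-y)\ee^{\ii ky}\dd y$ for $k\in\Cp$. As $\kappa\to+\infty$,
\begin{equation}\label{limits}
\kappa\,b(\ii\kappa)\to\beta(0)=-\frac q2,\qquad\kappa B(\ii\kappa)\to g(0)=\frac q2 .
\end{equation}

Now consider
\[
W=\frac{1+2d\,bB}{1+z}.
\]
Since $b=\ord(k^{-1})$, we have $db/(1+z)\in\cH^\infty$, and so $W\in\cH^2$. On the real line,
\[
W=\frac1{1+z}+\Bigl(1+z+\frac1{1+z}\Bigr)|b|^2+\frac{2ab\rho}{1+z}.
\]
There $z$ is imaginary. Put $\theta=|1+z|^{-1}$, so that $\Re(1+z)^{-1}=\theta^2$. Using $|a|^2=1+|b|^2$ we find
\[
\Re W\ge\theta^2+(1+\theta^2)|b|^2-2\theta|a||b|=(\theta|a|-|b|)^2\ge0 .
\]
By the Poisson formula, $\Re W\ge0$ in $\Cp$. For $k=\ii\kappa$ we have $z=2\kappa x>0$, and \eqref{limits} gives
\[
0\le(1+z)\Re W(\ii\kappa)\longrightarrow1-x^2q^2\qquad\text{as }\kappa\to+\infty.\qedhere
\]
\end{proof}

\section{Estimates of the derivatives}

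\subsection{Away from the boundary}

\begin{lem}\label{interior}
For $x>0$, $t\ge T_0(u)$ and $n\geq0$ we have
\begin{equation}\label{derest}
|\partial_x^nq(x,t)|\le C_nx^{-n-1},
\end{equation}
where $C_n$ depends only on $n$ and $u$.
\end{lem}

\begin{proof}
Let $F=\partial_y^nH(2x+\cdot,t)$. By Lemma \ref{symbols}(b), $LF$ has a symbol bounded by $Cx^{-n}$. By \eqref{divide}, $|F(0)|\le Cx^{-n}\int|d|^{-1}\dd k$. Thus
\[
|\partial_y^nH(y,t)|\le Cy^{-n-1}.
\]
Next, since $|q|\le1/x$, the iteration of \eqref{volt} preserves the bounds $|\alpha|,|\beta|\le1/(2x)$. Indeed,
\[
\int_x^\infty\frac{\dd s}{2s^2}=\frac1{2x},\qquad
\frac1{2x+y}+\int_0^{y/2}\frac{\dd s}{2(x+s)^2}=\frac1{2x}.
\]
Let $\alpha_n,\beta_n$ be the values of $\partial_y^n\alpha,\partial_y^n\beta$ at $y=0$. Differentiating \eqref{M1}, \eqref{M2} in $y$, we get $|\alpha_n|+|\beta_n|\le Cx^{-n-1}$ for $n\ge1$. We have just seen this for $n=0$. By \eqref{goursat},
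\[
q=-2\beta_0,\qquad\partial_x\alpha_n=q\beta_n,\qquad\partial_x\beta_n=2\beta_{n+1}+q\alpha_n .
\]
So $\partial_x^nq$ is a polynomial in the $\alpha_j,\beta_j$. It is homogeneous of weight $n+1$ when $\alpha_j,\beta_j$ are given weight $j+1$.
\end{proof}

\subsection{Near the boundary}

\begin{lem}\label{boundary}
If $v\in C_b^\infty(\R_+)$, then $q\in C_b^\infty(\R_+\times\R_+)$. If $q=0$ for $t\le1$, the bounds on $q$ and its derivatives depend only on the bounds on $v$ and its derivatives.
\end{lem}

\begin{proof}
For $t\le T_0+1$ there is nothing to prove. For $x\ge1$ and $t\geq T_0$ we use Lemma \ref{interior} and \eqref{mkdv}. It remains to consider $0\le x\le1$, $t\ge T_0$. In this proof $\|\cdot\|$ is the norm of $L^2(0,1)$, and constants do not depend on $t$.

Let $\ell$ be the quadratic polynomial in $x$ such that $\ell=q$ at $x=0$, and $\ell=q$, $\ell_x=q_x$ at $x=1$. All its derivatives are bounded. Put
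\[
f_n=\partial_t^n(q-\ell),\qquad y_n(t)=\int_0^1(1+x)f_n^2\,\dd x .
\]
Note that $\|f_n\|\le\|\partial_xf_n\|$. Multiplying the equation for $f_n$ by $2(1+x)f_n$ gives
\begin{equation}\label{en}
y_n'+3\|\partial_xf_n\|^2\le4\int_0^1(1+x)f_n\,\partial_x\partial_t^n(q^3)\,\dd x+C\|f_n\|.
\end{equation}
After an integration by parts this implies
\begin{equation}\label{en2}
y_n'+2\|\partial_xf_n\|^2\le C\bigl(1+\|\partial_t^n(q^3)\|^2\bigr).
\end{equation}

\emph{The case $n=0$.} The first term on the right of \eqref{en} equals
\[
-3\int_0^1q^4\,\dd x+4\int_0^1\bigl((1+x)\ell\bigr)_xq^3\,\dd x+\ord(1),
\]
which is bounded above. So $y_0'+\frac12y_0+\|\partial_xf_0\|^2\le C$. Hence $\|q\|\le C$, and $m=1+\|\partial_xf_0\|$ satisfies
\[
\int_t^{t+1}m^2\le C,\qquad\|q\|_\infty^2\le Cm .
\]

\emph{The case $n=1$.} The right-hand side of \eqref{en2} is at most $Cm^2(1+y_1)$. By \eqref{mkdv}, $f_1=F_{xx}$ for a function $F$ with $\|F\|\le Cm$. The interpolation inequality $\|F_{xx}\|^3\le C\|F\|\,\|F_{xxx}\|^2+C\|F\|^3$ gives
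\[
\|\partial_xf_1\|^2\ge c\,m^{-1}(1+y_1)^{3/2}-Cm^2 .
\]
Therefore $Z=(1+y_1)^{-1/2}$ satisfies $Z'\ge c\,m^{-1}-Cm^2Z$. It follows that
\[
Z(t+1)\ge c\,\exp\Bigl(-C\int_t^{t+1}m^2\Bigr)\int_t^{t+1}m^{-1}\ge c'>0 .
\]
Thus $\|q_t\|\le C$. Integrating \eqref{mkdv} from $x=1$, we see that $q_{xx}-2q^3$ is bounded. At an interior maximum of $|q|$ in $x$ we have $qq_{xx}\le0$. So $q$ is bounded.

\emph{The case $n\ge2$.} Suppose that $g=\partial_t^{n-1}q$ is bounded in $L^2$, and that the lower $t$-derivatives are bounded in $L^\infty$. Then $\|\partial_t^{n-1}(q^3)\|\le C$, and
\[
\partial_t^nq=-\partial_x\bigl(g_{xx}-2\partial_t^{n-1}(q^3)\bigr).
\]
This equation has two consequences. First, integration from $x=1$ bounds $\|g_{xx}\|$, hence $\|g\|_\infty$, by $C(1+\|f_n\|)$. Since no term of $\partial_t^n(q^3)$ contains $g$ more than twice, we get $\|\partial_t^n(q^3)\|\le C(1+\|f_n\|)$. Second, $f_n=F_{xxx}$ with $\|F\|\le C$. Hence $\|f_n\|^2\le\delta\|\partial_xf_n\|^2+C_\delta$ for every $\delta>0$. Now \eqref{en2} gives $y_n'+\frac12y_n\le C$. So $\|\partial_t^nq\|$ and $\|g\|_\infty$ are bounded, and the induction proceeds.

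All $t$-derivatives of $q$ are thus bounded. The remaining derivatives are bounded by means of \eqref{mkdv}.
\end{proof}

\section{The Dirichlet problem for large time}

If $q$ and $\tilde q$ solve \eqref{mkdv}, their difference $w$ satisfies
\begin{equation}\label{diff}
w_t+w_{xxx}=6(Vw)_x,\qquad 0\le V=\tfrac13(q^2+q\tilde q+\tilde q^2)\le\max\{q^2,\tilde q^2\}.
\end{equation}

\subsection{Existence of solutions}
For the well-posedness theory in Sobolev spaces see \cite{BLuo,CK}. We give a short proof for the class used here. The data $u,v$ are called \emph{compatible} if every $v^{(n)}(0)$ equals the value of $\partial_t^nq(0,0)$ computed from $u$ and \eqref{mkdv}.

\begin{lem}\label{exist}
Compatible real data $u\in\Sch(\R_+)$, $v\in C^\infty(\R_+)$ determine a unique solution in the quarter plane.
\end{lem}

\begin{proof}
Uniqueness follows from \eqref{diff}, which gives $\frac{\dd}{\dd t}\int w^2\le6\int V_xw^2$.

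Let $X=L^2(\R_+,\ee^x\dd x)$. If $f(0)=0$, then
\[
-2\int_0^\infty\ee^xff_{xxx}\,\dd x\le\|f\|_X^2-3\|f_x\|_X^2 .
\]
For large $\mu$ and $F\in X$ one solves $\mu f+f_{xxx}=F$ on the line by the Fourier transform, and corrects $f(0)$ by a multiple of $\exp(-\mu^{1/3}x)$. So $-\partial_x^3$ with the condition $f(0)=0$ generates a semigroup on $X$. Fix $T$, and let $Y$ be the space of $f\in C([-1,T];X)$ with $f_x\in L^2(-1,T;X)$ and $f(0,t)=0$. Denote by $SF$ the solution of $f_t+f_{xxx}=F_x$ with zero boundary value and $f(\cdot,-1)=0$. By the inequality above, $S$ is bounded from $L^2(-1,T;X)$ to $Y$.

Extend $u$ to a Schwartz function on the line, and let $\tilde q$ be the corresponding global Schwartz solution of \eqref{mkdv} on the line \cite{K}. The function $g=v-\tilde q(0,\cdot)$ is flat at $t=0$, and we extend it by zero to $t<0$. For $0\le\theta\le1$ we look for $q=\tilde q+w$, where $w=f+\ell$, $f\in Y$ and $\ell=\theta g(t)\ee^{-x}$. The equation becomes
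\begin{equation}\label{fix}
f=S\bigl(N(w)+\ell_t-\ell\bigr),\qquad N(w)=2(\tilde q+w)^3-2\tilde q^3 .
\end{equation}
Since $\|f\|_\infty^2\le2\|f\|_X\|f_x\|_X$, the right-hand side is a smooth map into $Y$, and $\|q\|_\infty^2\in L^2(-1,T)$. Iteration on short intervals then shows that the linearization $f\mapsto f-6S(q^2f)$ is invertible, with inverse bounded in terms of the $Y$-norm of the solution. In the same way \eqref{fix} has at most one solution.

The solutions of \eqref{fix} are bounded in $Y$. This follows from the energy inequality, because $\ee^x\ell$ does not depend on $x$ and hence
\[
2\int\ee^xfN(w)_x\le-3\int\ee^xw^4+C\Bigl(1+\int\ee^x(|w|^3+w^2)\Bigr)\le C(1+\|f\|_X^2).
\]
By the implicit function theorem, the solution $f=0$ at $\theta=0$ continues up to $\theta=1$. It vanishes for $t\le0$.

Finally, shift $t$ in $\tilde q$ and $g$ by a small parameter. The solution depends smoothly on this parameter, and by uniqueness it is the shift of $f$. As $T$ is arbitrary, all $t$-derivatives of $f$ belong to $Y$. The equation then shows that all derivatives of $f$ are continuous with values in $X$.
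\end{proof}

\subsection{Contraction}

\begin{lem}\label{contr}
Let $q,\tilde q\in C_b^\infty(\R_+\times[t_0,t_1])$ be real solutions of \eqref{mkdv} with the same Dirichlet value. Suppose that $x^2q^2\le\frac{10}9$ and $x^2\tilde q^2\le\frac{10}9$. Then, with an absolute constant $C$,
\[
M(t_1)\le C(t_1-t_0)^{-1/9},\qquad\text{where }M(t)=\int_0^\infty x^{2/3}(q-\tilde q)^2\,\dd x .
\]
\end{lem}

\begin{proof}
The difference $w$ is $\ord(x)$ as $x\to0$ and satisfies $w^2\le5x^{-2}$. By interpolation, its derivatives are $\ord(x^{-9/10})$ as $x\to\infty$. So the integrals below converge and no boundary terms occur. Put $\eta=w/x$ and $\theta=x^2V\in[0,\frac{10}9]$. From \eqref{diff} and $2ww_{xxx}=(w^2)_{xxx}-3(w_x^2)_x$ we get
\[
-M'=\int_0^\infty x^{-1/3}\Bigl[2w_x^2-\tfrac8{27}\eta^2+8\theta\eta^2+12\theta\eta w_x\Bigr]\dd x .
\]
We subtract twice the identity
\[
0=\int_0^\infty(x^{-4/3}w^2)_x\,\dd x=\int_0^\infty x^{-1/3}\bigl[2\eta w_x-\tfrac43\eta^2\bigr]\dd x
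\]
and complete the square:
\[
-M'=\int_0^\infty x^{-1/3}\Bigl[2\bigl(w_x+(3\theta-1)\eta\bigr)^2+\Bigl(\tfrac{10}{27}+2\theta(10-9\theta)\Bigr)\eta^2\Bigr]\dd x .
\]
Hence $-M'\ge\frac{10}{27}J$, where $J=\int_0^\infty x^{-7/3}w^2\,\dd x$.

We conclude by an argument of Nash type. Splitting the integral at $x=R$ gives $M\le R^3J+15R^{-1/3}$. If $M>0$, the choice $R=(30/M)^3$ gives $J\ge\frac12M(M/30)^9$. Thus $M'\le-cM^{10}$, and the lemma follows.
\end{proof}

Part II of the theorem follows from Part I and Lemma \ref{contr}. Letting $t_0\to-\infty$ in the lemma we also obtain:
\begin{equation}\label{uniq}
\parbox{0.85\textwidth}{\emph{A real solution $q\in C_b^\infty(\R_+\times\R)$ of \eqref{mkdv} with $x^2q^2\le\frac{10}9$ is determined by its Dirichlet value.}}
\end{equation}

\subsection{Proof of Part III}

\emph{Existence and uniqueness of $q^*$.} Let $\chi$ be smooth, with $\chi(t)=0$ for $t\le1$ and $\chi(t)=1$ for $t\ge2$. Let $q_j$ be the solution for $t\ge-j$ with zero initial function and Dirichlet value $\chi(t+j)v^*(t)$. It vanishes for $t\le1-j$. By Part I and Lemma \ref{boundary}, $x|q_j|\le1$, and every derivative of $q_j$ is bounded uniformly in $j$. A subsequence converges, locally with all derivatives, to some $q^*\in\cE$ with Dirichlet value $v^*$. It is unique by \eqref{uniq}. In particular $q^*$ inherits every period of $v^*$. It also inherits the estimates \eqref{derest}.

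\emph{Convergence.} We use the following consequence of \eqref{uniq}. Let $q_j,\tilde q_j$ be solutions for $t\ge-t_j$, where $t_j\to\infty$. Suppose that they are bounded by $1/x$, that each derivative is bounded uniformly in $j$, and that $q_j(0,t)-\tilde q_j(0,t)\to0$ for every $t$. Then
\begin{equation}\label{stab}
\sup_{x\geq0}|\partial_x^n(q_j-\tilde q_j)(x,0)|\to0\qquad\text{for all }n.
\end{equation}
Indeed, from any subsequence we can extract one along which $q_j$ and $\tilde q_j$ converge locally to elements of $\cE$. The two limits have the same Dirichlet value, so they coincide. The bound $1/x$ makes the convergence uniform in $x$, and the derivatives follow by interpolation.

By Part I and Lemma \ref{boundary}, we may apply \eqref{stab} to the time translates of $q$ and $q^*$. This proves \eqref{conv}.

Suppose that $v=v^*$ for large $t$. By Lemma \ref{contr} and the Cauchy--Schwarz inequality, the $L^1$ norm of $q-q^*$ on unit intervals of $\R_+$ is $\ord(t^{-1/18})$, uniformly in the interval. Interpolation with the bounded derivatives of high order gives the stated rate.

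\emph{Almost periodicity.} Suppose that $v^*(\cdot+s_j)$ converges uniformly. Apply \eqref{stab} to the translates of $q^*$ by $t_j+s_j'$ and $t_j+s_j''$, where $t_j$ is arbitrary and $s_j',s_j''$ are subsequences of $s_j$. It shows that $\partial_x^nq^*(\cdot,\cdot+s_j)$ is uniformly Cauchy. By Bochner's criterion, $q^*$ and its derivatives are almost periodic in $t$, uniformly in $x$, if $v^*$ is almost periodic. \qed

\section{Inverse problem for periodic solutions}

We use the classical dressing theorem \cite{ZS,AS} in the following form; cf.\ also \cite[\S6]{BK}. \emph{Let $H\in C^\infty(\R;\Sch(\R_+))$ be a real solution of \eqref{airy}, and let the operator with kernel $H(y+y',t)$ have norm less than $1$ for all $t$. If $\alpha,\beta$ solve \eqref{M1}, \eqref{M2}, then $-2\beta(x,0,t)$ belongs to $C^\infty(\R;\Sch(\R_+))$ and solves \eqref{mkdv}, and $\alpha,\beta$ are the kernels of its Jost solution.}

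From now on ``periodic'' means $\tau$-periodic in $t$. The notation $\ord(x^{-\infty})$ stands for rapid decrease of all derivatives, uniformly in $t$. Part IV follows from Part III and the next three assertions.

\begin{stats*}
\textup{1.} The map $(c_n)\mapsto q^0$ is a bijection from the sequences satisfying Condition \textup{A} onto the periodic solutions which are $\ord(x^{-\infty})$.

\textup{2.} Every periodic $q^*\in\cE$ equals $q_\cR$ for exactly one $\cR$ satisfying \textup{A--B}.

\textup{3.} If $\cR$ satisfies \textup{A--B}, then $q_\cR\in\cE$.
\end{stats*}

\begin{proof}[Proof of Statement $1$]
Under Condition A the dressing theorem applies to \eqref{Hper} and gives a periodic solution $q^0$. By the last assertion of Lemma \ref{kernel}, \eqref{Hper} is the Marchenko kernel of $q^0$. So $q^0$ determines the $c_n$.

Conversely, the Marchenko kernel of a periodic solution of Schwartz class is periodic. By \eqref{airy}, its Fourier coefficients in $t$ satisfy $8H_n'''+2\pi\ii n\tau^{-1}H_n=0$. They decrease as $y\to\infty$, so $H_0=0$ and $H_n=c_n\ee^{\ii k_ny}$. The $c_n$ are the Fourier coefficients of the real smooth function $H(0,t)$. The norm in Condition A is at most $\sup_k|r(k,t)|<1$. By Lemma \ref{kernel} the solution is recovered from \eqref{M1}, \eqref{M2}.
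\end{proof}

For Statement 2 we need the behavior of $q^*$ at infinity.

\begin{lem}\label{far}
If $q^*\in\cE$ is periodic, then either $q^*=\ord(x^{-\infty})$, or $q^*=\pm(x+x_0)^{-1}+\ord(x^{-\infty})$ as $x\to\infty$, with a constant $x_0$.
\end{lem}

\begin{proof}
By Section 6.3, $q^*$ satisfies \eqref{derest}. Hence $|\partial_t^nq^*|\le C_nx^{-3n-1}$ for all $n$. Let $m(x)$ be the mean of $q^*$ over a period. Poincar\'e's inequality in $t$ gives $q^*-m=\ord(x^{-\infty})$; the derivatives are covered by interpolation. Averaging \eqref{mkdv} and integrating from infinity we find
\[
m''=2m^3+\ord(x^{-\infty}),\qquad m'^2-m^4=\ord(x^{-\infty}).
\]
The functions $U_\pm=m^2\pm m'$ satisfy $U_\pm'=\pm2mU_\pm+\ord(x^{-\infty})$. Put $P=\exp(2\int_1^xm)$. Since $|m|\le1/x$, we have $x^{-2}\le P\le x^2$ for $x\ge1$. Therefore
\[
U_\pm=\gamma_\pm P^{\pm1}+\ord(x^{-\infty})
\]
with constants $\gamma_\pm$. Their product is $\lim(m^4-m'^2)=0$. Replacing $q^*$ by $-q^*$ if necessary, we may assume $\gamma_+=0$.

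If $\gamma_-=0$ as well, then $2m^2=U_++U_-$ decreases rapidly, and we are in the first case. Otherwise $m^2\ge cx^{-2}$ for large $x$. Then $(1/m)'=1-U_+/m^2=1+\ord(x^{-\infty})$, and so $1/m=x+x_0+\ord(x^{-\infty})$.
\end{proof}

The two cases are related by the M\"obius invariance of the Schwarzian KdV equation \cite{W}. Let us say that a function $\sigma$ with $\sigma_x\ne0$ is \emph{attached} to $q$ if
\begin{equation}\label{att}
\sigma_{xx}=-2q\sigma_x,\qquad\sigma_t=2(q_x+q^2)\sigma_x .
\end{equation}

\subsubsection*{Properties of attached functions}
\begin{enumerate}
\item If $\sigma$ is attached to $q$, then $q$ solves \eqref{mkdv}. Indeed, \eqref{att} gives
\begin{equation}\label{logs}
(\log|\sigma_x|)_t=2q_{xx}-4q^3,
\end{equation}
and the $x$-derivative of \eqref{logs} is \eqref{mkdv}.
\item If $\sigma>0$ is attached to $q$, then $1/\sigma$ is attached to $\hat q=q+\sigma_x/\sigma$. This is a direct computation, in which $\hat q_x+\hat q^2=q_x+q^2$.
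\item Let $q$ be a periodic solution. If $q=\ord(x^{-\infty})$, the first equation \eqref{att} has a unique solution $\sigma=x+x_0+\ord(x^{-\infty})$ for each $x_0$. If $q=(x+x_0)^{-1}+\ord(x^{-\infty})$, it has a unique solution $\sigma=(x+x_0)^{-1}+\ord(x^{-\infty})$, which is decreasing and hence positive. In both cases $\sigma$ is periodic and attached to $q$. Indeed, the two sides of \eqref{logs} have the same $x$-derivative and vanish at infinity, so they are equal. The same argument then applies to the second equation \eqref{att}.
\end{enumerate}

\begin{proof}[Proof of Statement $2$]
By \eqref{qR}, $q_\cR=\varepsilon(x+x_0)^{-1}+\ord(x^{-\infty})$. So Lemma \ref{far} determines $\varepsilon$ and $x_0$. If $\varepsilon=0$, we apply Statement 1.

By symmetry it remains to treat $\varepsilon=1$. Let $\hat\sigma>0$ be the function attached to $q^*$ by Property 3. By Properties 2 and 1, $\sigma=1/\hat\sigma$ is attached to the periodic solution
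\[
q^0=q^*+\hat\sigma_x/\hat\sigma=\ord(x^{-\infty}).
\]
Since $\sigma=x+x_0+\ord(x^{-\infty})$, this function is given by \eqref{sigma}. It is positive, so Condition B holds. Statement 1 provides the $c_n$, and $q^*=q^0+\sigma_x/\sigma=q_\cR$.

Conversely, if $q^*=q_\cR$, then $1/\sigma$ is attached to $q^*$ and has the normalization of $\hat\sigma$. So $q^0$, and with it the $c_n$, are uniquely determined.
\end{proof}

\begin{proof}[Proof of Statement $3$]
By Properties 1--3, $q_\cR$ is a periodic solution of class $C_b^\infty$. We have to show that $x|q_\cR|\le1$. For $q^0$ this follows from Part I and periodicity. This settles the case $\varepsilon=0$.

Let $\varepsilon=1$, and fix the $c_n$. Condition B holds for $x_0$ in an open half-line. On it we consider
\[
\mu(x_0)=\sup_{x,t}\,x\,|q^0+\sigma_x/\sigma| .
\]
This function is continuous, because $\sigma\ge c(1+x)$ locally uniformly in $x_0$. Moreover $\limsup\mu(x_0)\le1$ as $x_0\to\infty$. Indeed, on bounded $x$-intervals $\sigma_x/\sigma\to0$, while for large $x$ the term $xq^0$ is small and $x\sigma_x/\sigma\le1+\mathrm{o}(1)$.

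If $\mu(x_0)^2\le\frac{10}9$, then by \eqref{uniq} $q_\cR$ coincides with the element of $\cE$ that has the same Dirichlet value. In that case $\mu(x_0)\le1$. So $\mu^2$ takes no value in $(1,\frac{10}9]$, and by continuity $\mu\le1$ on the whole half-line. The case $\varepsilon=-1$ is symmetric.
\end{proof}

This establishes Part IV and completes the proof of the theorem.

\end{document}
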